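\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Marstrand's Theorems in prescribed directions\\ for self affine carpets and invariant sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a Bedford-McMullen carpet with multiplicatively independent exponents and $\dim_H F>1$. We prove that in every direction of non-zero algebraic slope, the projection of $F$ has positive length and the essential supremum of the dimensions of the slices is $\dim_H F-1$. The directions in which this fails form a set of Hausdorff dimension zero.

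General invariant sets behave in the opposite way. We construct closed $\times m$ and $\times n$ invariant sets $X$ and $Y$, of dimension arbitrarily close to $1$, such that $X+uY$ is Lebesgue null for every algebraic $u$. This answers a question of Hochman in the negative. The sums can even be made null for any given gauge function $r^{1-o(1)}$.
\end{abstract}

\section{Introduction}
Let $\ell_{u,t}$ be the line $y=ux+t$, and let $\pi_u(x,y)=y-ux$. Suppose that $F\subset\R^2$ is compact and $\dim_H F>1$. By the work of Marstrand \cite{Mar}, for every $u$,
\begin{equation}\label{upper}
\dim_H (F\cap \ell_{u,t})\leq \dim_H F-1\quad\text{for almost every }t,
\end{equation}
and for almost every $u$,
\begin{equation}\label{lower}
\Leb(\pi_uF)>0\qquad\text{and}\qquad \esssup_t\ \dim_H (F\cap \ell_{u,t})=\dim_H F-1 .
\end{equation}
This does not tell us whether \eqref{lower} holds in a direction chosen in advance.

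Write $T_m(x)=mx \bmod 1$, and call $m,n$ independent if $\log n/\log m\notin\Q$. Furstenberg \cite{Fur70} conjectured that if $F$ is the product of a closed $T_m$ invariant set and a closed $T_n$ invariant set, with $m,n$ independent, then the bound \eqref{upper} holds on every line not parallel to an axis. This was proved by Shmerkin \cite{Shm} and Wu \cite{Wu}. Algom \cite{Alg} extended it to Bedford-McMullen carpets, with the star dimension in place of $\dim_H F$, and Algom and Wu \cite{AW1} improved his bound. It is also known that $\dim_H\pi_uF=1$ for all $u\neq0$, both for such products \cite{PS,HS} and for carpets \cite{FJS}.

All these results tolerate a loss of $2^{o(k)}$ at scale $2^{-k}$, so they cannot detect \eqref{lower}. The difference is real: Nazarov, Peres and Shmerkin \cite{NPS} found convolutions of Cantor measures in independent bases that have dimension one, yet are singular for a residual set of scalings.

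This paper has two objectives. The first is to prove \eqref{lower} for carpets in all non-zero algebraic slopes. The second is to show that invariance alone does not imply \eqref{lower}, even for the slope $1$.

\subsection{Main results}
\subsubsection{Projections and slices of Bedford-McMullen carpets}
Let $m>n\geq2$, let $[m]=\{0,\dots,m-1\}$, and let $\Gamma\subseteq[m]\times[n]$. The corresponding Bedford-McMullen carpet is
\[
F=\Big\{\Big(\sum_{i\geq1}x_im^{-i},\sum_{i\geq1}y_in^{-i}\Big):(x_i,y_i)\in\Gamma\Big\}.
\]

\begin{theorem}\label{carpets}
Let $F$ be a Bedford-McMullen carpet with independent exponents and $\dim_HF>1$. There is a set $\mathcal U\subset\R$ of Hausdorff dimension zero, containing no algebraic number other than $0$, such that for every $u\notin\mathcal U$,
\[
\Leb(\pi_uF)>0\qquad\text{and}\qquad \esssup_t\ \dim_H (F\cap \ell_{u,t})=\dim_H F-1 .
\]
\end{theorem}

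No assumption is made on the size of the exponents or on the arrangement of the digits. When the non-empty rows of $\Gamma$ have equal size, \cite{Alg} bounds every non-principal slice by $\dim_HF-1$. Theorem \ref{carpets} shows that this is sharp in each algebraic direction separately. The closest earlier lower bound is due to Algom and Wu \cite{AW2}, who found slices of large star dimension through carpets that contain a vertical segment.

Absolute continuity of prescribed projections was recently obtained by Algom, Rodriguez Hertz and Wang \cite{ARW} for nonlinear and for strongly irreducible systems, and by Jin and Sahlsten \cite{JS} for certain self similar ones. Carpets are linear and reducible, and in view of \cite{NPS} we expect the arithmetic of the slope to matter. We do not know whether $\pi_uF$ contains an interval, or whether the essential supremum is attained.

\subsubsection{Sums of invariant sets}
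Hochman \cite[Problem 4.10]{Hoc} asked whether $X+Y$ has positive Lebesgue measure whenever $X$ and $Y$ are closed, invariant under $T_m$ and $T_n$ for independent $m,n$, and $\dim_HX+\dim_HY>1$; see also \cite{GMR}. The answer is no.

\begin{theorem}\label{sums}
Let $m,n\geq2$, let $\epsilon>0$, and let $U\subset\R$ be countable. Let $\varphi$ be a gauge function with $\log\varphi(r)/\log r\to1$ as $r\to0$. There are closed sets $X,Y\subset[0,1]$, invariant under $T_m$ and $T_n$ respectively, such that $\dim_HX,\dim_HY>1-\epsilon$ and
\[
\mathcal H^\varphi(X+uY)=0\quad\text{for every }u\in U .
\]
\end{theorem}

Taking $\varphi(r)=r$, we see that \eqref{lower} can fail for $X\times Y$ in all algebraic directions at once. The ergodic measures of maximal entropy on $X$ and $Y$ have dimension close to $1$ and a singular convolution. For general $\varphi$, the Theorem shows that the equality $\dim_H(X+Y)=1$ of Hochman and Shmerkin \cite{HS} has no quantitative improvement valid for all invariant sets. Since $X\times Y$ is invariant under $T_m\times T_n$, Theorem \ref{carpets} does not extend to all such sets.

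\subsection{An entropy bound for random digit expansions}\label{setup}
Theorem \ref{carpets} follows from a statement about random points. Let $M>N\geq2$ be independent. Let $D_2\subsetneq[N]$, and for $y\in D_2$ let $D_1(y)\subsetneq[M]$, with $|D_1(y)|$ not depending on $y$. Assume that
\[
\sigma:=\frac{\log|D_1(y)|}{\log M}+\frac{\log|D_2|}{\log N}>1 .
\]
Let $(X_i,Y_i)$ be uniform on $\{(x,y):y\in D_2,\ x\in D_1(y)\}$, and let $B_i,B_i'$ be fair bits. The pairs and the bits are all independent. Fix integers $d_1,d_2,d_3$ with $d_1d_2\neq0$. For $u\neq0$ put
\begin{equation}\label{Z}
Z=\sum_{i\geq1}(Y_i+d_2B_i')N^{-i}-u\sum_{i\geq1}(X_i+d_1B_i+d_3B_i')M^{-i}.
\end{equation}
The \emph{periods} are the elements of the two families
\[
\Lambda_1=\{M^i/|ud_1|:i\in\Z\},\qquad \Lambda_2=\{N^i/|d_2|:i\in\Z\}.
\]
The \emph{position} of a period $\lambda$ is $\log\lambda$. We attach $X_i,B_i$ to the $i$-th period of $\Lambda_1$, and $Y_i,B_i'$ to the $i$-th period of $\Lambda_2$. Let $\mathcal Q_k$ be the finite partition generated by the variables whose position is at most $k$. We write $h$ for differential entropy, and take all logarithms to base $2$.

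\begin{theorem}\label{main}
For $u$ outside a set of Hausdorff dimension zero that contains no non-zero algebraic number, the following holds for all large $k$. Conditioned on any atom of $\mathcal Q_k$, the variable $Z$ has a density, and its entropy is at least $-k-C\sqrt k$.
\end{theorem}

\subsection{On the proof of Theorem \ref{main}}
The bits damp the Fourier transform of $Z$ at every frequency that has many non-zero digits in base $M$ or in base $N$. Reserving some digits for this purpose is an idea of Shmerkin and Solomyak \cite{Shm14,SS}, who use it to get power decay. For a given slope we only have a Stewart type bound \cite{Ste}, which guarantees about $\log K/\log\log K$ digits at frequency $2^K$. This is far too weak to absorb a loss of $2^{o(K)}$.

We proceed in two stages. First we count frequencies with few digits. The quantitative Subspace Theorem shows that their positions are nearly determined, and Algom's slicing Theorem controls their digits locally. It follows that among $K$ consecutive scales, $Z$ can lose a non-negligible amount of entropy only at $2^{(\log K)^{1/4}}$ of them.

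Next we switch the bits on gradually. By Baker's Theorem, every frequency has a digit in each of about $\log K/\log\log K$ disjoint ranges of positions. The bits in any one range therefore gain entropy comparable to the loss at the scales just above that range. Since the loss sits on few scales, this gives a differential inequality which forces the loss to vanish rapidly. Proving absolute continuity by bounding the entropy loss goes back to Garsia \cite{Gar}; see also Varj\'u \cite{Var}.

\medskip
\noindent\textbf{Notation} We write $\|x\|$ for the distance to the nearest integer and $\hgt$ for the logarithmic Weil height. Constants $C,c>0$, explicit or implied, may depend on the data of Section \ref{setup} and on other fixed parameters, but never on the scales.

\medskip
\noindent\textbf{Organization} Section \ref{prelim} collects the tools we use. In Section \ref{results} we prove Theorem \ref{sums}, and deduce Theorem \ref{carpets} from Theorem \ref{main}. Sections \ref{digits}--\ref{proof} prove Theorem \ref{main}. Three routine Lemmas are proved in Section \ref{remaining}.

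\section{Preliminaries}\label{prelim}
\subsection{Entropy}
All random variables below have finite variance. If $Y$ has a bounded density and $V$ is independent of $Y$, the \emph{gain} $h(Y+V)-h(Y)$ is the mutual information $I(V;Y+V)$. Hence:
\begin{itemize}
\item The gain is non-negative.
\item Its average can only increase when we condition on data independent of $V$.
\item It can only decrease when an independent summand is added to $Y$ (submodularity, cf.\ \cite{KV}).
\end{itemize}
If $Y$ has density $f$, let
\[
\Hel(Y,a)=\int\big(\sqrt{f(x)}-\sqrt{f(x-a)}\big)^2dx\ \leq\ \int|f(x)-f(x-a)|\,dx .
\]
This also decreases when an independent summand is added to $Y$. Its square root is even and subadditive in $a$.

We fix two kinds of noise. Let $G^{(j)}$ be i.i.d., with a Schwartz density whose Fourier transform is supported in $[-1,1]$. For $t\in\Z$ put $G_t=\sum_{j\geq t}2^{-j}G^{(j)}$. The Fourier transform of $G_t$ is supported in $[-2^t,2^t]$, and $h(G_t)=h(G_0)-t$.

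Next, put $\delta=1/(4M)$. Let $V$ be an integer valued variable with rapidly decaying tails such that $\E e^{2\pi iVx}=0$ whenever $\|x\|\geq\delta$. For instance, take $\PP(V=j)$ proportional to $|\hat\psi(j)|^2$, where $\psi$ is a smooth bump supported in $(-\delta/2,\delta/2)$.

\begin{Lemma}\label{hel}
Let $B$ be a fair bit, and let $Y,B,V$ be independent. For all $a\in\R$,
\[
h(Y+aB)-h(Y)\geq c\Hel(Y,a),\qquad h(Y+aV)-h(Y)\leq C\Hel(Y,a).
\]
\end{Lemma}

\begin{Lemma}\label{cont}
Let $f_1,f_2$ be probability densities with second moments $O(1)$, and put $e=\|f_1-f_2\|_2$. Then $|h(f_1)-h(f_2)|\leq C\big(e^{1/2}+e\|f_1+f_2\|_2\big)$.
\end{Lemma}

\subsection{Two Diophantine Theorems}
Since $M,N$ are independent, $\hgt(M^iN^j)\asymp|i|+|j|$. We use the following case of Baker's Theorem.

\begin{theorem}[\cite{BW}]\label{baker}
Let $\gamma>0$ be algebraic. For $r\in\Q\setminus\{0\}$ and $i,j\in\Z$, the number $|\gamma rM^iN^j-1|$ is either $0$ or at least $2^{-C(1+\hgt r)\log(2+|i|+|j|)}$.
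\end{theorem}

We also use the interval result of Evertse and Ferretti, together with their description of the exceptional subspace.

\begin{theorem}[{\cite[Theorem 1.2 and (1.7)]{EF}}]\label{EF}
Let $\mathcal P$ be a finite set of places of $\Q$ containing $\infty$, let $k\geq2$ and let $0<\rho\leq1$. For $v\in\mathcal P$ let $L_1^v,\dots,L_k^v$ be $k$ of the forms $x_1,\dots,x_k,x_1+\dots+x_k$. Let $c_{iv}$ be reals with $\sum_ic_{iv}=0$ for each $v$ and $\sum_v\max_ic_{iv}\leq1$. Consider the set of $Q\geq k^{1/\rho}$ for which some $x\in\Q^k$, with no vanishing non-empty subsum, satisfies
\[
\prod_{v\in\mathcal P}\max_i|L_i^v(x)|_vQ^{-c_{iv}}\cdot\prod_{v\notin\mathcal P}\max_i|x_i|_v\leq Q^{-\rho}.
\]
This set is covered by at most $10^52^{2k}k^{10}\rho^{-2}\ln(6k/\rho)$ intervals $[Q_j,Q_j^{\omega})$, where $\omega=\rho^{-1}\ln 6k$.
\end{theorem}

\subsection{Slices of product sets}
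For a sequence $\omega$ of elements of $D_2$ let
\[
F_\omega=\Big\{\sum_{i\geq1}x_iM^{-i}:x_i\in D_1(\omega_i)\Big\}\times\Big\{\sum_{j\geq1}y_jN^{-j}:y_j\in D_2\Big\}.
\]
Algom \cite[Theorem 1.7(1)]{Alg} proved that $\overline{\dim}_B(F_\omega\cap\ell)\leq\sigma-1$ for every $\omega$ and every line $\ell$ not parallel to an axis. We need this uniformly, for tubes. A \emph{square of generation $T$} of $F_\omega$ is obtained by fixing the first $\lfloor T/\log M\rfloor$ digits $x_i$ and the first $\lfloor T/\log N\rfloor$ digits $y_j$. There are $\asymp2^{\sigma T}$ such squares.

\begin{Lemma}\label{tube}
Uniformly in $\omega$ and in lines $\ell$ whose slope lies in a given compact subset of $\R\setminus\{0\}$, at most $2^{(\sigma-1)T+o(T)}$ squares of generation $T$ come within $C2^{-T}$ of $\ell$.
\end{Lemma}

\section{Proof of the main results}\label{results}
\subsection{Proof of Theorem \ref{carpets}}
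Fix $1<s<\dim_HF$. Consider the words in $\Gamma^r$ with one fixed vector of letter frequencies, within $1/r$ of McMullen's optimal weights \cite{McM}. They define a carpet with exponents $(m^r,n^r)$ whose non-empty rows have equal size. By Stirling's formula its dimension tends to $\dim_HF$ as $r\to\infty$; this approximation is used in \cite{FJS}.

Since $\dim_HF>1$, the set $\Gamma$ contains two letters in the same row, and two letters in different rows. Append to each word one letter from the first pair and then one from the second. Put $M=m^{r+2}$ and $N=n^{r+2}$, and choose the extended words independently and uniformly. We get a random point $P\in F$ for which $\pi_uP$ is a translate of a variable $Z$ as in \eqref{Z}. If $r$ is large then $\sigma>s$.

Let $u$ be as in Theorem \ref{main}. Then $Z$ has a density $f$, so $\Leb(\pi_uF)>0$. Let $Q_k$ be the random atom of $\mathcal Q_k$, and let $f_Q$ be the density of $Z$ given $Q$. It is supported on an interval of length $C2^{-k}$, so $\int f_Q\log^-(2^{-k}f_Q)\leq C$. Theorem \ref{main} now gives
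\[
\E\log^+\big(2^{-k}f_{Q_k}(Z)\big)\leq C\sqrt k .
\]
By Markov's inequality and Borel-Cantelli, almost surely $f_{Q_k}(Z)\leq2^{k+o(k)}$ along $k=j^4$. Since $\PP(Q)\leq C2^{-\sigma k}$ for every atom, almost surely
\[
\PP(Q_k\mid Z)=\frac{\PP(Q_k)f_{Q_k}(Z)}{f(Z)}\leq2^{-(\sigma-1)k+o(k)}
\]
along this sequence, and hence along all $k$ by monotonicity.

The atoms of $\mathcal Q_k$ correspond to rectangles of sides $\asymp2^{-k}$ with disjoint interiors. By Billingsley's Lemma, for almost every value of $Z$ the conditional law of $P$ has dimension at least $\sigma-1$. It is carried by a slice of $F$ of slope $u$. Thus $\dim_H(F\cap\ell_{u,t})>s-1$ for a set of $t$ of positive measure.

Let $s$ increase to $\dim_HF$ along a sequence, and let $\mathcal U$ be the union of the exceptional sets. The opposite inequality is \eqref{upper}. \qed

\subsection{Proof of Theorem \ref{sums}}
We first note that sparse systems of Diophantine conditions cost little dimension.

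\begin{Lemma}\label{bohr}
For $j\geq1$ let $\mathcal A_j\subset\Z$ be finite and let $P_j,Q_j$ be positive integers. Let $Y$ be the set of $y$ with the following property: for every $j$ there is a residue $r_j$ such that
\[
\|an^ky\|\leq1/Q_j\qquad\text{for all }a\in\mathcal A_j\text{ and all }k\geq0\text{ with }k\equiv r_j \bmod P_j .
\]
Then $Y$ is closed and $T_n$ invariant, and
\[
\dim_HY\geq d:=1-\sum_j\frac{|\mathcal A_j|\log Q_j}{P_j\log n}.
\]
\end{Lemma}

\begin{proof}
Closedness and invariance are clear. Let $Y_J\supseteq Y$ be defined by the conditions with $j\leq J$, and let $R$ be a multiple of $P_1,\dots,P_J$. Sort the points $y\in\frac1{n^R-1}\Z/\Z$ according to the interval of length $1/Q_j$ containing $an^ky \bmod 1$, for all $j\leq J$, $a\in\mathcal A_j$ and multiples $k<R$ of $P_j$. There are at most $n^{(1-d)R}$ classes. These points have period $R$, so differences within one class lie in $Y_J$. Hence $\overline{\dim}_BY_J\geq d$.

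For a closed invariant set $E$, let $N_R(E)$ count the closed $n$-adic arcs of length $n^{-R}$ that meet $E$. This is submultiplicative in $R$, so $N_R(Y_J)\geq n^{dR}$ for every $R$. By compactness $N_R(Y)=N_R(Y_J)$ for large $J$. Thus $Y$ has box dimension at least $d$, and this equals $\dim_HY$ by \cite{Fur67}.
\end{proof}

Let $u_1,u_2,\dots$ list each element of $U$ infinitely often. At stage $j$ we impose one condition on $X$ and one on $Y$. Write $u=u_j$. Choose an integer $E$ with $2/E<\epsilon2^{-j}$, and then $P$ with
\[
n^P\geq100,\qquad \frac{(E+1)\log100}{P\log n}<\epsilon2^{-j}.
\]
Let $L$ be large, to be fixed below, and put $R=\lfloor L\log m/(3\log n)\rfloor$. By Dirichlet's Theorem, for each $i\in\{0,L,2L,\dots,EL\}$ there are integers $a_i,c_i$ with
\[
1\leq c_i\leq100n^R,\qquad |uc_im^i-a_i|\leq(100n^R)^{-1}.
\]
In Lemma \ref{bohr}, use the data $(\mathcal A_j,P_j,Q_j)=(\{1\},EL,m^{2L})$ and the base $m$ to define $X$. Use the data $(\{a_i\},P,100)$ and the base $n$ to define $Y$. Whatever $L$ is chosen at each stage, both sets have dimension greater than $1-\epsilon$.

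Let $x\in X$ and $y\in Y$. For some $k<EL$ we have $\|m^kx\|\leq m^{-2L}$. So $\|m^ix\|\leq m^{-L}$ for some $i\in\{0,L,\dots,EL\}$. There is also $0\leq r<P$ such that $\|a_in^ky\|\leq1/100$ whenever $k\equiv r \bmod P$. Put $\xi_l=c_im^in^{r+lP}$ for $0\leq l\leq l^*:=\lfloor R/P\rfloor-1$. If $L$ is large then
\[
\|\xi_lx\|\leq100n^{2R}m^{-L}\leq\tfrac1{100},\qquad \|\xi_luy\|\leq\|a_in^{r+lP}y\|+\tfrac1{100}\leq\tfrac2{100}.
\]
So $z=x+uy$ satisfies $\|\xi_lz\|\leq3/100$ for all $l\leq l^*$.

Each component of $\{z:\|\xi_lz\|\leq3/100\}$ meets at most $0.06n^P+2\leq n^P/10$ components of the next such set. Hence, for fixed $(i,r)$, the possible $z$ are covered by $C\xi10^{-l^*}$ intervals of length $1/\xi$, where $\xi=\xi_{l^*}$ and $C$ depends only on $u$. As $L\to\infty$ with $E,P$ fixed, we have $\log\xi\asymp L\asymp l^*$, so $\xi\varphi(1/\xi)=2^{o(L)}$. There are only $(E+1)P$ pairs $(i,r)$. So we can fix $L$ such that $X+u_jY$ has a cover of mesh and $\varphi$-sum at most $2^{-j}$. \qed

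\section{Frequencies with few digits}\label{digits}
We now begin the proof of Theorem \ref{main}. For $\xi\in\R$ and an interval $I$ let
\[
\Sigma(\xi)=\{\log\lambda:\|\xi/\lambda\|\geq\delta\},\qquad \tau_I(\xi)=\sum_{\log\lambda\in I}\|\xi/\lambda\|^2,
\]
where $\lambda$ runs over both families of periods.

Let $\zeta\neq0$, and call $t=\log|\zeta|$ its \emph{top}. For a period $\lambda$, let $\lambda^+$ be the next period in its family, and let $r_\lambda$ be $\zeta$ minus a nearest multiple of $\lambda$. The \emph{digit} of $\zeta$ at $\lambda$ is the integer $(r_{\lambda^+}-r_\lambda)/\lambda$, of modulus at most $M$. If it is non-zero then $|r_{\lambda^+}|\geq\lambda/2$. So
\begin{equation}\label{touch}
\text{a non-zero digit at }\lambda\quad\text{implies}\quad\|\zeta/\lambda^+\|\geq2\delta .
\end{equation}
In particular, if $\zeta=\xi-\xi'$ then $\log\lambda^+\in\Sigma(\xi)\cup\Sigma(\xi')$.

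Let $\lambda_i$ be the least element of $\Lambda_i$ above $2|\zeta|$. Keeping the digits at positions $\geq t-S$, we get $\zeta/\lambda_1=a+O(2^{-S})$ and $\zeta/\lambda_2=b+O(2^{-S})$, with $a\in\Z[1/M]$ and $b\in\Z[1/N]$. We call $(a,b)$ the \emph{head of depth $S$}. For $S\geq C$ we have $|a|,|b|\asymp1$ and
\begin{equation}\label{head}
\frac{\lambda_1a}{\lambda_2b}=1+O(2^{-S}).
\end{equation}

The next Lemma is the only place where $u$ is restricted. The argument is that of Stewart \cite{Ste}.

\begin{Lemma}\label{gap}
For $u$ outside a set of Hausdorff dimension zero that contains no non-zero algebraic number, the following holds for all large integers $K$, with $A=\lceil\log K\rceil^2$. If $\zeta$ has top $t\leq K$ and $S$ is a positive integer with $AS\leq t$, then $\Sigma(\zeta)$ meets $[t-AS,t-S]$.
\end{Lemma}

\begin{proof}
Suppose not. By \eqref{touch}, the head $(a,b)$ of depth $AS$ has height $O(S)$. Then \eqref{head} reads
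\[
|d_2/(ud_1)|\,M^iN^{-j}a/b=1+O(2^{-AS}),\qquad i,j\asymp t .
\]
Let $u$ be algebraic. The left side is not $1$, because $\hgt(M^iN^{-j})\geq cAS$. So Theorem \ref{baker} gives $AS\leq CS\log K$, which is false for large $K$.

In general, if $u$ lies in a given compact subset of $\R\setminus\{0\}$, the display places $u$ in one of $CK2^{CS}$ intervals of length $C2^{-AS}$. For every $s>0$ the sum of $K2^{CS}2^{-sAS}$ over $S\geq1$ and large $K$ converges. So the set of $u$ that fail for infinitely many $K$ has dimension zero.
\end{proof}

Call $\zeta$ \emph{$(L,S)$-sparse} if the positions of the non-zero digits in its head of depth $S$ are covered by $L$ intervals of length $c_0S/L^2$. The constant $c_0$ is fixed in the next proof, and does not depend on $L$.

\begin{Lemma}\label{rigid}
There is $C_1$ with the following property. For $L\geq1$ and $\Theta\geq2$ there is a set $\mathcal E$ of at most $C(L)\Theta^5$ numbers such that, if $S\notin\mathcal E$ is a positive power of $2$, there are no two $(L,S)$-sparse frequencies whose tops satisfy $C_1S\leq|t-t'|\leq\Theta S$.
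\end{Lemma}

\begin{proof}
Put $\epsilon=c_0/L^2$. We may assume $S\geq C(L)$. Let $(a,b)$ and $(a',b')$ be the two heads. By \eqref{head},
\[
\varrho ab'-a'b=O(2^{-S}),\qquad \varrho=M^iN^{-j}\asymp1,\qquad |i|,|j|\asymp|t-t'| .
\]
Group the digits of each head according to the $L$ intervals and multiply out. We get an equation $x_0+x_1+\dots=0$ in $\Z[1/MN]$, in which $x_0=O(2^{-S})$ and there are at most $2L^2$ further terms. We omit terms that vanish. For $l\geq1$ we have $x_l=n_l\eta_l$, where $n_l$ is an integer, $|n_l|\leq2^{3\epsilon S}$, and
\[
\eta_l=\varrho M^{-e}N^{-e'}\ \text{(first type)}\qquad\text{or}\qquad\eta_l=M^{-e}N^{-e'}\ \text{(second type)},\qquad0\leq e,e'\leq CS .
\]
Let $\mathcal P$ consist of $\infty$ and the primes dividing $MN$. For $l\geq1$, let $y_{lv}$ be $\log|\eta_l|_v$ if $v$ is finite and $\log|\eta_l|+3\epsilon S$ if $v=\infty$, rounded up to a multiple of $\epsilon S$. Then $|x_l|_v\leq2^{y_{lv}}$. By the product formula, if $c_0$ is small then
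\[
0\leq\sum_{v\in\mathcal P}y_{lv}\leq S/(8L^2).
\]
Split the equation into minimal vanishing subsums. We claim that one of them, with index set $J$, satisfies
\begin{equation}\label{saving}
\sum_{v\in\mathcal P}\Big(\sum_{l\in J}y_{lv}-\max_{l\in J}y_{lv}\Big)\leq-S/4,
\end{equation}
for suitable $y_{0v}\geq\log|x_0|_v$ if $0\in J$.

Suppose first that some $J\not\ni0$ contains terms $l,l'$ of both types. Then $\sum_v\max_Jy_{\cdot v}\geq\hgt(\eta_l/\eta_{l'})\geq S$ if $C_1$ is large, and \eqref{saving} follows.

Otherwise each subsum without $x_0$ has a single type. So $x_0\neq0$, and the terms of the first type in the subsum $J\ni0$ add up to $\varrho ab'$. One of them has modulus at least $c/L^2$. We may therefore take $y_{0v}=\max_{J\setminus\{0\}}y_{lv}$ for finite $v$, and $y_{0\infty}=\max_{J\setminus\{0\}}y_{l\infty}-S/2$. Again \eqref{saving} follows.

If $|J|=2$, then \eqref{saving} contradicts the product formula. So $|J|=k+1\geq3$. Apply Theorem \ref{EF} to the vector formed by $k$ of the terms. It has no vanishing subsum, and the last term is minus its sum. At each $v$ use the $k$ forms left after discarding a largest $y_{lv}$, and let $\bar y_v$ be the mean of the remaining $y_{lv}$. Put
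\[
Q=2^{C_2\Theta S},\qquad c_{lv}=(y_{lv}-\bar y_v)/\log Q,\qquad \rho=1/(4kC_2\Theta),
\]
with $C_2$ so large that the normalization in Theorem \ref{EF} holds. By \eqref{saving}, the product in that Theorem is at most $2^{\sum_v\bar y_v}\leq Q^{-\rho}$.

The forms and the $c_{lv}$ depend only on the array $(y_{lv}/S)$. This takes at most $C(L)\Theta^2$ values, since $(i,j)$ has $O(\Theta^2)$ possible values up to an error $S$. Each array gives at most $C(L)\Theta^2\log\Theta$ intervals. Each interval contains $Q$ for at most $C(L)\log\Theta$ powers of two $S$.
\end{proof}

\section{Sums over frequencies}\label{count}
For an interval $I=(s,t]$ and a choice of rows $\omega_i\in D_2$, let
\[
U_I=\sum_jY_jN^{-j}-u\sum_iX_iM^{-i},\qquad w_I(\xi)=|\E e^{2\pi i\xi U_I}|^2 .
\]
Here the sums are over the indices with position in $I$. In this Section the variables are independent, with $Y_j$ uniform on $D_2$ and $X_i$ uniform on $D_1(\omega_i)$. For $\beta\geq0$ define
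\[
\ZZ_\beta(I)=\sup\sum_{\xi\in E}w_I(\xi)2^{-\beta\tau_I(\xi)},\qquad H_\beta(T)=\sup_{|I|\leq T}\log\ZZ_\beta(I).
\]
The first supremum is over all $\omega$ and all $2^s$-separated sets $E\subset\R$ of diameter at most $2^t$.

For $s<r<t$, split $E$ by half-open intervals of length $2^r$. In each, pick a point where the weight of $(r,t]$ is largest. The points in the even intervals are $2^r$-separated, and so are those in the odd ones. Hence
\begin{equation}\label{submult}
\ZZ_\beta((s,t])\leq2\ZZ_\beta((s,r])\ZZ_\beta((r,t]).
\end{equation}

\begin{Lemma}\label{zero}
$H_0(T)=o(T)$.
\end{Lemma}

\begin{proof}
Let $I=(s,t]$ and $t-s=T$. By Lemma \ref{tube}, $U_I$ lies in any given interval of length $2^{-t}$ with probability at most $2^{-T+o(T)}$. Fix $\xi_0\in E$. Multiply the law of $U_I$ by $e^{2\pi i\xi_0x}$, and convolve with the uniform density on $[0,2^{-t-2}]$. The resulting function $\phi$ is supported on an interval of length $C2^{-s}$, and $\|\phi\|_2^2\leq\|\phi\|_\infty\leq2^{s+o(T)}$. For $\xi\in E$ we have $w_I(\xi)\leq2|\hat\phi(\xi_0-\xi)|^2$. By the large sieve inequality, the sum of these is at most $C2^{-s}\|\phi\|_2^2$.
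\end{proof}

The following Proposition improves such a bound.

\begin{Proposition}\label{boot}
Let $\beta>0$ and $0<\epsilon<1$. For large $W$ there are $T\asymp\log W$, $\kappa\asymp H_{\beta/2}(T)+(\log W)^\epsilon$, and a family of intervals of length $T$, called special blocks, such that:
\begin{enumerate}
\item An interval of length $W$ meets at most $2^{C\kappa\log(2+T/\kappa)}$ special blocks.
\item If $|I|\leq W$ and $I$ meets no special block, then $\log\ZZ_\beta(I)\leq C\kappa$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $T$ be the least power of $2$ above $C_3\log W$. Put $H=H_{\beta/2}(T)$ and $\kappa=C_4(H+(\log W)^\epsilon)$, where $C_3,C_4$ are large. For $k\in T\Z$ define the block $I_k=(k-T,k]$, and let $I_k^*=(k-2T,k]$. Call $I_k$ \emph{special} if some $\zeta$ with top in $I_k$ has $\tau_{I_k^*}(\zeta)\leq8\kappa$.

\medskip
\noindent\textbf{Proof of part (1)} By \eqref{touch}, the head of depth $T$ of such a $\zeta$ has $O(\kappa)$ non-zero digits. So there are at most $2^{C\kappa\log(2+T/\kappa)}$ possible heads. Suppose that two non-adjacent blocks within distance $W$ give the same head. Then \eqref{head} gives $M^iN^{-j}=1+O(2^{-T})$ with $0<|i|,|j|\leq CW$. This contradicts Theorem \ref{baker} if $C_3$ is large.

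\medskip
\noindent\textbf{Stops} For part (2), by \eqref{submult} we may assume that $I=(s,t]$ is a union of blocks. Say that $k$ is a \emph{stop} of $\xi$ if $I_k\subseteq I$ and either $I_k$ is the lowest block of $I$, or
\[
\tau_{I_k^*}\big(2^{k-2T}\lfloor\xi/2^{k-2T}\rfloor\big)>\kappa .
\]
The rounding changes $\tau_{I_k^*}$ by at most $4$. Therefore:
\begin{itemize}
\item[(a)] If $\xi$ has $J$ stops then $\tau_I(\xi)\geq(J-1)\kappa/4$.
\item[(b)] If $I_k\subseteq I$ and $k$ is a stop of neither $\xi$ nor $\xi'$, then the top of $\xi-\xi'$ is not in $I_k$. Indeed, $\tau_{I_k^*}(\xi-\xi')\leq8\kappa$, and $I_k$ is not special.
\item[(c)] Points in the same dyadic interval of length $2^{p-2T}$ have the same stops $k\geq p$.
\end{itemize}
We list the stops in decreasing order.

\medskip
\noindent\textbf{Labels} Let $\Theta\asymp(\log W)^{\epsilon/20}$ be a power of $2$, and put $S_i=T\Theta^i$. Fix a constant $L$ so large that
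\begin{equation}\label{L}
\Theta^{1-\beta\delta^2L/4}\leq1/\log W .
\end{equation}
Say that a dyadic interval \emph{branches} for $\xi$ if both its halves meet $\Sigma(\xi)\cap I$. The number of these is at most $|\Sigma(\xi)\cap I|\leq\delta^{-2}\tau_I(\xi)$.

Let $k$ be a stop of $\xi$, and let $k^-$ be the preceding stop, with $k^-=t+T$ for the first one. Let $\Delta$ be the largest power of $2$ not exceeding $\min(k^--k,k-s)$. A level $i\geq2$ is \emph{relevant} if $S_{i+2}\leq\Delta$. It is \emph{crowded} if it is relevant and $[k-S_{i+1},k+S_{i+1}]$ contains more than $L\log\Theta$ branching intervals with length in $(S_{i-2},S_{i-1}]$. The \emph{label} of $k$ consists of $\Delta$, a bit telling which term attains the minimum, and the set $\mathcal C$ of crowded levels.

For fixed $i$, the intervals $[k-S_{i+1},k+S_{i+1}]$ of the stops at which $i$ is relevant are disjoint and lie in $I$. Different levels count branching intervals of different lengths. Together with (a), this shows that if the labels of $\xi$ have crowded sets $\mathcal C_1,\dots,\mathcal C_J$, then
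\begin{equation}\label{pay}
\tau_I(\xi)\geq\frac{(J-1)\kappa}8+\frac{\delta^2L\log\Theta}2\sum_j|\mathcal C_j| .
\end{equation}

\medskip
\noindent\textbf{Few stops share a label} Let $E'$ be a set of diameter at most $2^{k^--T}$ whose points have $k^-$ as a stop, or are at the start, $k^-=t+T$. Assume that their next stops all have the same label. We claim that the set $P$ of these next stops satisfies
\begin{equation}\label{few}
|P|\leq2^{(\log W)^\epsilon}\Theta^{|\mathcal C|}.
\end{equation}
Choose a constant $A'$, a power of $2$, so large that $L'=4(3+8L\log A')$ satisfies $1/A'\leq c_0/L'^2$. Let $\mathcal E$ be given by Lemma \ref{rigid} for $L'$ and $2\Theta^2$. Then $|\mathcal E|\leq C(\log W)^{\epsilon/2}$.

Let $n_i$ be the largest number of points of $P$ in a closed interval of length $S_i$. Always $n_i\leq\Theta n_{i-1}$. Call $i$ \emph{good} if it is relevant, is not crowded, and $(S_{i-2},S_{i-1}]$ does not meet $\mathcal E$. We show that $n_i\leq n_{i-1}+4$ for good $i$.

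Otherwise, some interval of length $S_i$ contains stops $p_1>\dots>p_r$ with $p_3-p_{r-2}>S_{i-1}$. Take three points of $E'$ whose next stops are $p_1,p_2,p_3$. By (b) their diameter is at most $2^{p_1}$. By (c) it is at least $2^{p_3-2T}$. So two of them have a difference $\zeta$ with top in $[p_3-2T,p_1]$. In the same way we get a difference $\zeta'$ with top in $[p_r-2T,p_{r-2}]$. The distance between these tops lies in $[S_{i-1}/2,2S_i]$.

Consider the scales $S=S_{i-2}A'^j\leq S_{i-1}/(2C_1)$, $j\geq1$. There are at least $\log\Theta/(2\log A')$ of them. Level $i$ is not crowded for any of the four points involved. So for one such $S$, these points together have at most $8L\log A'$ branching intervals with length in $(S/A',S]$ in the neighbourhoods of their stops. These neighbourhoods contain everything within $2S$ of the two tops.

For each of the four points $\xi$, the part of $\Sigma(\xi)$ within $S$ of either top is therefore covered by $3+8L\log A'$ intervals of length $S/A'$. By \eqref{touch}, both $\zeta$ and $\zeta'$ are $(L',S)$-sparse. This contradicts Lemma \ref{rigid}.

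The label confines $P$ to an interval of length $\Delta$. At most $|\mathcal C|+|\mathcal E|$ relevant levels are not good, and $n_1\leq2\Theta$. Hence $|P|\leq\Theta^3(2\Theta+4\log W)\Theta^{|\mathcal C|+|\mathcal E|}$, which gives \eqref{few}.

\medskip
\noindent\textbf{Summation} Let $E$ be as in the definition of $\ZZ_\beta(I)$, and fix a sequence of $J$ labels. We claim that the sum of $w_I2^{-\beta\tau_I/2}$, over the points of $E$ with these labels, is at most
\begin{equation}\label{prod}
\prod_{j\leq J}2^{1+H}\,2^{(\log W)^\epsilon}\Theta^{|\mathcal C_j|}.
\end{equation}
Split the points according to their first stop $k$; by \eqref{few} there are few parts. By (b), each part has diameter at most $2^k$. Bound the weights of the blocks above $k$ by $1$. Split further by half-open intervals of length $2^{k-T}$. As in \eqref{submult}, the maxima of the weight of $I_k$ on these pieces add up to at most $2^{1+H}$. Now repeat in each piece with the next stop. After the last stop, each piece is at most one point. This proves \eqref{prod}.

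Use \eqref{pay} for the remaining factor $2^{-\beta\tau_I/2}$, and sum over the labels. By \eqref{L} we have $\sum_{\mathcal C}\Theta^{(1-\beta\delta^2L/4)|\mathcal C|}\leq3$. So
\[
\ZZ_\beta(I)\leq2^{\beta\kappa/16}\sum_{J\geq1}\Big(C\log W\cdot2^{H+(\log W)^\epsilon-\beta\kappa/16}\Big)^J .
\]
If $C_4$ is large, the term in parentheses is at most $1/2$.
\end{proof}

\begin{Corollary}\label{thin}
Let $\beta,\epsilon>0$. For large $W$ there are special blocks, of length $O(\log W)$, such that an interval of length $W$ meets at most $2^{(\log W)^\epsilon}$ of them, and $\ZZ_\beta(I)\leq2^{(\log W)^\epsilon}$ whenever $|I|\leq W$ and $I$ meets none of them.
\end{Corollary}

\begin{proof}
By Lemma \ref{zero}, Proposition \ref{boot} holds with $\kappa=o(T)$. Then an interval of length $W$ meets $W^{o(1)}$ special blocks, and \eqref{submult} gives $H_\beta(W)\leq W^{o(1)}$. This holds for every $\beta>0$. So we may assume $\epsilon<1$ and apply the Proposition again, with $\epsilon/2$ in place of $\epsilon$. Now $\kappa=O((\log W)^{\epsilon/2})$.
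\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
Let $u$ be as in Lemma \ref{gap}. Fix a large $k$, and condition throughout on an atom of $\mathcal Q_k$.

Given probabilities $p=(p_\lambda)$, let $Z_p$ be obtained from $Z$ as follows. For each period $\lambda$ of position greater than $k$, independently, keep the bit attached to $\lambda$ with probability $p_\lambda$, and otherwise set it to $0$. Define
\[
\Phi(p,t)=-\E\,h(Z_p+G_t),
\]
where $h$ is computed for a given set of retained bits and $\E$ averages over this set. Then $\Phi$ decreases in $p$, increases in $t$, and satisfies $\Phi(p,t)\leq t+C$.

Put $\eta=(1-\log N/\log M)/8$. If $K$ is large and $K^{1/3}\leq W\leq\eta K$, then
\begin{equation}\label{far}
M^{-i}\leq2^{-K-5W}\quad\text{whenever }Y_i\text{ has position greater than }K-2W .
\end{equation}

\begin{Proposition}\label{step}
Let $K,W$ be integers with $K$ large, $K^{1/3}\leq W\leq\eta K$ and $K-2W\geq k$. Let $p\geq1/2$. Let $p'$ be obtained by adding $1/8$ to $p_\lambda$ for all positions in $(K-2W,K]$, and assume $p'\leq1$. Then
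\[
\Phi(p',K)\leq\Phi(p,K-W)+2^{-(\log K)^{1/6}} .
\]
\end{Proposition}

We first deduce the Theorem. Put $K_0=k+\lceil\sqrt k\rceil$, $W_j=\lfloor\eta(K_{j-1}-k)\rfloor$ and $K_j=K_{j-1}+W_j$. Each position lies in at most three of the intervals $(K_j-2W_j,K_j]$. So, starting from $p=1/2$, we may apply Proposition \ref{step} to each pair $(K_j,W_j)$ in turn. The errors have a bounded sum, since $K_j-k$ grows geometrically. Hence
\[
-h(Z+G_{K_j})\leq K_0+C\qquad\text{for all }j .
\]
The laws of $Z+G_{K_j}$ have bounded second moments and converge to the law of $Z$. By lower semicontinuity of relative entropy, $Z$ has a density and $-h(Z)\leq K_0+C$. This is Theorem \ref{main}.

It remains to prove Proposition \ref{step}. For $0\leq q\leq1/8$, let $p_q$ be obtained by adding $q$ in place of $1/8$. Define the loss at scale $t$ by
\[
d(t)=\Phi(p_q,t)-\Phi(p_q,t-1).
\]
By submodularity, $0\leq d(t)\leq h(G_{t-1})-h(G_t)=1$. Let $A=\lceil\log K\rceil^2$.

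\subsection{The loss is concentrated on few scales}
\begin{Lemma}\label{local}
There is a set $\mathcal N$ of at most $2^{(\log K)^{1/4}}$ integers in $(K-W,K]$ such that the sum of $d(t)$ over the other integers in this interval is at most $2^{-2(\log K)^{1/6}}$.
\end{Lemma}

\begin{proof}
Apply Corollary \ref{thin} with $\beta=1$, $\epsilon=1/10$ and length $K$. Put $R=\lceil2^{(\log K)^{1/5}}\rceil$, and let $\mathcal N$ consist of the integers of $(K-W,K]$ within $R+1$ of a special block. The other integers form at most $2^{(\log K)^{1/10}}+1$ runs $t_1+1,\dots,t_2$. Fix one of them, and put $s=t_1-R$. Then $I=(s,t_2]$ lies in $(K-2W,K]$ and meets no special block.

The total loss over this run is the average gain from adding $G_{t_1}-G_{t_2}$ to $Z_{p_q}+G_{t_2}$. It can only increase under conditioning. We condition on all the variables in \eqref{Z}, except those with position in $I$ and those $X_i$ for which $Y_i$ has position in $I$.

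By \eqref{far}, if $X_i$ has position in $I$ then $Y_i$ has now been fixed. So, up to a constant, $Z_{p_q}=Z'+Z''$. Here $Z'$ is the sum of $U_I$, for some choice of rows, and of independent terms $\pm B/\lambda$, one for each retained bit $B$ with position in $I$. The error $Z''$ collects the terms $u(X_i+d_3B_i')M^{-i}$ for which $Y_i$ has position in $I$. By \eqref{far}, $|Z''|\leq2^{-K-4W}$. Averaging over the retained bits, the Fourier transform of $Z'$ satisfies
\[
\E|\widehat{Z'}(\xi)|^2=w_I(\xi)\prod_{\log\lambda\in I}\big(1-(p_q)_\lambda\sin^2(\pi\xi/\lambda)\big)\leq w_I(\xi)2^{-2\tau_I(\xi)} .
\]
For $|\xi|\leq2^K$, adding $Z''$ changes the Fourier transform by $O(2^{-4W})$.

Let $f_i$ be the density of $2^s(Z'+Z''+G_{t_i})$. Both have second moment $O(1)$. An integral over $|\xi|\leq2^{t_2}$ is an average of sums over $2^s$-separated sets. So Plancherel's Theorem gives $\E\|f_i\|_2^2\leq C\ZZ_1(I)$.

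To bound $f_1-f_2$ we split the frequencies in two. If $|\xi|\leq2^{t_1-R/2}$, then $|\widehat G_{t_1}(\xi)-\widehat G_{t_2}(\xi)|\leq C2^{-R/2}$. If $2^{t_1-R/2}<|\xi|\leq2^{t_2}$, apply Lemma \ref{gap} with $S=A^j$ for all $j$ with $A^{j+1}\leq R/2$. This gives $\tau_I(\xi)\geq c\log R/\log A$. Therefore
\[
\E\|f_1-f_2\|_2^2\leq C\ZZ_1(I)\,2^{-c(\log K)^{1/5}/\log\log K}.
\]
Now $\ZZ_1(I)\leq2^{(\log K)^{1/10}}$. By Lemma \ref{cont} and Cauchy-Schwarz, the loss over the run is at most $2^{-(\log K)^{0.19}}$. Sum over the runs.
\end{proof}

\subsection{The bits recover the loss many times}
Let $\mu$ be the measure with mass $d(t)$ at each $t\in\mathcal N$. Let $g$ be the measure that gives the position of each period $\lambda$ in $(K-2W,K]$ the mass
\[
\E\Hel(Z_{p_q}+G_K,1/\lambda).
\]
We write $|\mu|$ and $|g|$ for the total masses.

\begin{Lemma}\label{range}
Let $t\in(K-W,K]$ and $S\geq A$ be integers with $(A+2)S\leq W$. Then
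\[
\mu((t-S,t])\leq Cg\big((t-(A+2)S,t-S]\big)+K^{-3}.
\]
\end{Lemma}

\begin{proof}
Put $s=t-(A+2)S$. Let $V^*=\sum V_\lambda/\lambda$, where the sum is over positions in $(s,t-S]$ and the $V_\lambda$ are independent copies of $V$. Fix the retained bits and write $Y=Z_{p_q}$. Since gains are non-negative,
\begin{align*}
h(Y+G_{t-S})-h(Y+G_t)\leq\ &\big[h(Y+G_t+V^*)-h(Y+G_t)\big]\\
&+\big[h(Y+G_{t-S}+V^*)-h(Y+G_t+V^*)\big].
\end{align*}
By submodularity and Lemma \ref{hel}, the first bracket is at most $C\sum\Hel(Y+G_K,1/\lambda)$, over the same positions. The second bracket is at most $h(G_{t-S}+V^*)-h(G_t+V^*)$.

We claim that the Fourier transform of $G_t+V^*$ is supported in $[-2^s,2^s]$. If it is non-zero at $\xi$, then $\xi$ has top $t'\leq t$, and $\Sigma(\xi)$ does not meet $(s,t-S]$. Lemma \ref{gap} excludes $t'>t-2S$. If $s<t'\leq t-2S$, then the position of the least $\lambda\in\Lambda_1$ above $2|\xi|$ lies in $\Sigma(\xi)\cap(s,t-S]$. This proves the claim.

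So, after scaling by $2^s$, the densities of $G_t+V^*$ and $G_{t-S}+V^*$ have bounded second moments and Fourier transforms supported in $[-1,1]$. Their $L^2$ distance is $O(2^{-S})$. By Lemma \ref{cont} the second bracket is $O(2^{-S/2})$, which is less than $K^{-3}$. Now average over the retained bits.
\end{proof}

\begin{Lemma}\label{ratio}
If $|\mu|\geq1/K$ then $|g|\geq\rho|\mu|$, where $\rho=(\log K)^{2/3}$.
\end{Lemma}

\begin{proof}
Suppose that $|g|<\rho|\mu|$. Call $t\in\mathcal N$ bad if $g((t-S,t])>2\rho\mu((t-S,t])$ for some $S>0$. Choosing such intervals greedily from the top, we cover the bad points by disjoint ones. So the bad points have $\mu$-measure at most $|\mu|/2$. Hence there is a point $t$ that is not bad and has $\mu(\{t\})\geq|\mu|/(4|\mathcal N|)\geq K^{-2}$.

Put $S_j=A(A+2)^j$ and $\phi_j=g((t-S_j,t])$. We have $S_j\leq W$ for all $j\leq J$, where $J\geq c\log K/\log\log K$. For $j<J$, Lemma \ref{range} gives
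\[
\phi_{j+1}-\phi_j\geq c\mu((t-S_j,t])\geq\frac{c\phi_j}{2\rho}.
\]
In particular $\phi_1\geq c|\mu|/|\mathcal N|$. Since $\phi_J\leq\rho|\mu|$, we get
\[
\rho|\mathcal N|\geq c\,(1+c/2\rho)^{J-1}\geq2^{c(\log K)^{1/3}/\log\log K}.
\]
This contradicts $|\mathcal N|\leq2^{(\log K)^{1/4}}$.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
The function $q\mapsto\Phi(p_q,K)$ is a polynomial. By Russo's formula, minus its derivative is the sum, over the bits with position in $(K-2W,K]$, of the average gain from adding that bit.

By \eqref{far}, the coefficient of the bit at $\lambda$ in \eqref{Z} is $\pm1/\lambda+O(2^{-K-4W})$. Also $\Hel(Y+G_K,a)\leq C2^K|a|$ for every $Y$ independent of $G_K$. So Lemma \ref{hel} and the properties of $\Hel$ give
\begin{equation}\label{russo}
-\frac{d}{dq}\Phi(p_q,K)\geq c|g|-CW2^{-4W}.
\end{equation}
Put
\[
y(q)=\Phi(p_q,K)-\Phi(p,K-W)-2^{-2(\log K)^{1/6}}-1/K .
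\]
This function is non-increasing. Since $\Phi(p_q,K-W)\leq\Phi(p,K-W)$, Lemma \ref{local} gives $y(q)\leq|\mu|-1/K$. In particular $y(0)\leq|\mathcal N|$. While $y>0$, Lemma \ref{ratio} and \eqref{russo} give $y'\leq-c\rho y$. Hence
\[
y(1/8)\leq2^{(\log K)^{1/4}-c(\log K)^{2/3}},
\]
which proves the Proposition. \qed

\section{Remaining proofs}\label{remaining}
\noindent\textbf{Proof of Lemma \ref{hel}}
\begin{proof}
Let an integer valued variable take the value $j$ with probability $\pi_j$. Let $f_j$ be the density of $Y+aj$, and put $\bar f=\sum\pi_jf_j$. The gain is $\sum\pi_jD(f_j\|\bar f)$, where $D$ is relative entropy. Write $e(f,f')=\int(\sqrt f-\sqrt{f'})^2$. Since $f_j/\bar f\leq1/\pi_j$, the standard comparison of the two divergences gives
\[
e(f_j,\bar f)\leq D(f_j\|\bar f)\leq C\big(1+\log(1/\pi_j)\big)\,e(f_j,\bar f).
\]
For a fair bit, the left inequality and the triangle inequality give the first claim. For $V$, convexity and the triangle inequality give $e(f_j,\bar f)\leq\sum_l\pi_l(j-l)^2\Hel(Y,a)$. The second claim follows, because $\pi_j$ decays rapidly.
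\end{proof}

\noindent\textbf{Proof of Lemma \ref{cont}}
\begin{proof}
For $x,y\geq0$ we have $|x\log x-y\log y|\leq C(|x-y|^{3/4}+|x-y|(x+y))$. The second term is handled by Cauchy-Schwarz. By H\"older's inequality, the integral of $|f_1-f_2|^{3/4}$ is at most $(2R)^{5/8}e^{3/4}$ over $[-R,R]$. Using the second moments, it is at most $CR^{-5/4}$ over the complement. Take $R=e^{-2/5}$.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{tube}}
\begin{proof}
We use Furstenberg's microset argument \cite{Fur08}. Suppose that for some $\gamma>\sigma-1$ and arbitrarily large $T$, at least $2^{\gamma T}$ squares of generation $T$ of some $F_\omega$ come within $C2^{-T}$ of an admissible line. Put the uniform probability measure $\nu$ on one point of each.

Fix $\sigma-1<\gamma'<\gamma$. Choose a square $Q$, of generation $j\leq T$, that maximizes $2^{\gamma'j}\nu(Q)$. The maximum is at least $1$ and at most $C2^{\gamma'j+2(T-j)-\gamma T}$. Hence $T-j\to\infty$. By maximality, the subsquares of $Q$ of generation $j+i\leq T$ have measure at most $2^{-\gamma'i}\nu(Q)$.

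Rescale $Q$ to the unit square. Its eccentricity is bounded, so we obtain a probability measure on some $F_{\omega'}$, supported within $C2^{j-T}$ of a line whose slope stays in a compact subset of $\R\setminus\{0\}$. Pass to a limit along a subsequence. The limit measure is carried by a non-principal slice of some $F_{\omega''}$, and gives mass $O(r^{\gamma'})$ to balls of radius $r$. This contradicts Algom's Theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alg} A. Algom, Slicing theorems and rigidity phenomena for self-affine carpets, \emph{Proc. Lond. Math. Soc.} 121 (2020), 312--353. Numbering as in arXiv:1811.07424.
\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, Absolutely continuous convolutions and projections of fractal measures, arXiv:2609.36035.
\bibitem{AW1} A. Algom and M. Wu, Improved versions of some Furstenberg type slicing theorems for self-affine carpets, arXiv:2107.02068.
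\bibitem{AW2} A. Algom and M. Wu, Large slices through self affine carpets, arXiv:2303.17197.
\bibitem{BW} A. Baker and G. W\"ustholz, Logarithmic forms and group varieties, \emph{J. Reine Angew. Math.} 442 (1993), 19--62.
\bibitem{EF} J.-H. Evertse and R. G. Ferretti, A further improvement of the Quantitative Subspace Theorem, \emph{Ann. of Math.} 177 (2013), 513--590.
\bibitem{FJS} A. Ferguson, T. Jordan and P. Shmerkin, The Hausdorff dimension of the projections of self-affine carpets, \emph{Fund. Math.} 209 (2010), 193--213.
\bibitem{Fur67} H. Furstenberg, Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation, \emph{Math. Systems Theory} 1 (1967), 1--49.
\bibitem{Fur70} H. Furstenberg, Intersections of Cantor sets and transversality of semigroups, in \emph{Problems in Analysis}, Princeton, 1970, 41--59.
\bibitem{Fur08} H. Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 405--422.
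\bibitem{Gar} A. M. Garsia, Entropy and singularity of infinite convolutions, \emph{Pacific J. Math.} 13 (1963), 1159--1169.
\bibitem{GMR} D. Glasscock, J. Moreira and F. K. Richter, Additive and geometric transversality of fractal sets in the integers, arXiv:2007.05480.
\bibitem{Hoc} M. Hochman, Dimension theory of self-similar sets and measures, \emph{Proceedings of the ICM}, Rio de Janeiro, 2018.
\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012), 1001--1059.
\bibitem{JS} X. Jin and T. Sahlsten, Diophantine conditions for absolute continuity of projections for self-similar measures, arXiv:2611.12607.
\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983), 457--490.
\bibitem{Mar} J. M. Marstrand, Some fundamental geometrical properties of plane sets of fractional dimensions, \emph{Proc. London Math. Soc.} 4 (1954), 257--302.
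\bibitem{McM} C. McMullen, The Hausdorff dimension of general Sierpi\'nski carpets, \emph{Nagoya Math. J.} 96 (1984), 1--9.
\bibitem{NPS} F. Nazarov, Y. Peres and P. Shmerkin, Convolutions of Cantor measures without resonance, \emph{Israel J. Math.} 187 (2012), 93--116.
\bibitem{PS} Y. Peres and P. Shmerkin, Resonance between Cantor sets, \emph{Ergodic Theory Dynam. Systems} 29 (2009), 201--221.
\bibitem{Shm14} P. Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, \emph{Geom. Funct. Anal.} 24 (2014), 946--958.
\bibitem{Shm} P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \emph{Ann. of Math.} 189 (2019), 319--391.
\bibitem{SS} P. Shmerkin and B. Solomyak, Absolute continuity of self-similar measures, their projections and convolutions, \emph{Trans. Amer. Math. Soc.} 368 (2016), 5125--5151.
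\bibitem{Ste} C. L. Stewart, On the representation of an integer in two different bases, \emph{J. Reine Angew. Math.} 319 (1980), 63--72.
\bibitem{Var} P. P. Varj\'u, Absolute continuity of Bernoulli convolutions for algebraic parameters, \emph{J. Amer. Math. Soc.} 32 (2019), 351--397.
\bibitem{Wu} M. Wu, A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets, \emph{Ann. of Math.} 189 (2019), 707--751.
\end{thebibliography}

\end{document}
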